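\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\G{\Gamma}
\def\g{\mathfrak g}
\def\n{\mathfrak n}
\def\oo{\mathfrak o}
\def\m{\mathfrak m}
\def\T{\mathcal T}
\def\OO{\mathcal O}
\def\wS{\widehat S}
\def\wM{\widehat M}
\def\aut{{\rm Aut}}
\def\out{{\rm Out}}
\def\GL{{\rm GL}}
\def\hom{{\rm Hom}}
\def\ad{\operatorname{ad}}
\def\ab{{\rm ab}}
\def\ext{{\textstyle\bigwedge}}

\title{Actions of superrigid lattices on free and free pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group whose integral representations are all completely reducible over $\Q$
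has only finite images in $\out(F_n)$. This applies to lattices in
${\rm Sp}(m,1)$, $m\ge2$, and in ${\rm F}_4^{-20}$, as well as to irreducible
lattices of higher rank. We deduce it by proving that every $p$-adic analytic
subgroup of the outer automorphism group of a finitely generated free pro-$p$
group is virtually solvable. The same results hold for surface groups.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Kaimanovich--Masur and Farb--Masur \cite{KM,FM}, an irreducible
lattice in a semisimple Lie group of real rank at least two has only finite
images in mapping class groups. For $\out(F_n)$ this conclusion was reached by
Bridson and Farb \cite{BF} for non-uniform lattices, and by Bridson and Wade
\cite{BW} in general. The theorem of Bridson and Wade applies to every
\emph{$\Z$-averse} group, that is, every group in which no normal subgroup of a
finite-index subgroup maps onto $\Z$. Later work has enlarged the target to outer
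automorphism groups of right-angled Artin groups \cite{Wade} and of torsion-free
hyperbolic groups \cite{Hae}, allowed Chevalley groups over general rings as
the source \cite{Mim}, and replaced homomorphisms by cocycles \cite{GHL}. These
arguments exploit a shortage of normal subgroups, or of actions on hyperbolic
spaces, that is typical of higher rank.

Lattices in the rank-one groups ${\rm Sp}(m,1)$, $m\ge 2$, and
${\rm F}_4^{-20}$ are also superrigid \cite{Cor}. Yeung \cite{Y1,Y2} has studied
their homomorphisms to mapping class groups by means of harmonic maps. As far as
we know, their homomorphisms to $\out(F_n)$ have not been determined, and the
methods above do not apply. A uniform lattice of this kind is a hyperbolic group,
so it has non-abelian free normal subgroups \cite{Del} and infinite-dimensional
second bounded cohomology \cite{EF}. It has property (T), but so does
$\aut(F_n)<\out(F_{n+1})$ for large $n$ \cite{KKN}. We shall show that the linear
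representations of such a lattice nevertheless control its outer actions on free
groups.

Throughout, $\pi$ denotes a non-abelian free group of finite rank or the
fundamental group of a closed orientable surface of genus at least two, $p$ is any
prime, and $\Pi$ is the pro-$p$ completion of $\pi$. Call a group $\G$
\emph{$\Z$-reductive} if $\Q^r$ is a completely reducible $\G$-module for every
$r$ and every homomorphism $\G\to\GL(r,\Z)$. Define \emph{$\Z_p$-reductive} in the
same way, using $\Q_p^r$ and $\GL(r,\Z_p)$.

\begin{thmA}\label{t:main}
Let $\G$ be a group.
\begin{enumerate}
\item If $\G$ is $\Z$-reductive, then every homomorphism $\G\to\out(\pi)$ has
finite image.
\item If $\G$ is $\Z_p$-reductive, then every homomorphism $\G\to\out(\Pi)$ has
finite image.
\end{enumerate}
\end{thmA}

The group $\G$ need not be finitely generated. Combining the theorem with Starkov's
vanishing theorem \cite{Sta} gives the following.

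\begin{corA}\label{c:lattice}
Let $\G$ be a lattice in a connected semisimple Lie group $G$. Suppose that no
epimorphism from $G$ to a Lie group locally isomorphic to ${\rm SO}(m,1)$ or
${\rm SU}(m,1)$ carries $\G$ to a lattice. Then every homomorphism from $\G$ to
$\out(\pi)$ or to $\out(\Pi)$ has finite image.

In particular, every homomorphism to $\out(F_n)$ from a lattice in
${\rm Sp}(m,1)$, $m\ge2$, or in ${\rm F}_4^{-20}$ has finite image.
\end{corA}

The corollary includes all irreducible lattices of higher rank. For these it
enlarges the target of \cite{BW} from $\out(F_n)$ to the uncountable compact group
$\out(\Pi)$. The two exceptional families have to be excluded, since each
${\rm SO}(m,1)$ and ${\rm SU}(m,1)$ with $m\ge 2$ contains a lattice that maps onto
$\Z$ \cite{Mil,Kaz}. Mapping class groups of orientable hyperbolic surfaces of
finite type embed in the groups $\out(\pi)$, so we also obtain an independent proof
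for those targets. We do not know whether every $\Z$-averse group is
$\Z$-reductive. A statement containing both Theorem~\ref{t:main}(1) for free groups
and the theorem of Bridson and Wade is given in Section~\ref{s:alt}.

These results come from a theorem about pro-$p$ groups.

\begin{thmA}\label{t:padic}
Every closed $p$-adic analytic subgroup of $\out(\Pi)$ is virtually solvable.
\end{thmA}

For example, when $\Pi$ is free of rank $d$, the surjection
$\out(\Pi)\to\GL(d,\Z_p)$ has no continuous section over any closed subgroup that
is not virtually solvable.

We use no geometry of Outer space or Teichm\"uller space. Our treatment of the
Torelli group is a variant of the arguments of Bass--Lubotzky \cite{BL} and
Bridson--Wade \cite[\S2.2]{BW}. Passing from a discrete group to a $p$-adic Lie
algebra of vector fields is the method of Cantat and Xie \cite{CX}. Formal
linearization at a fixed point goes back to Hermann and Guillemin--Sternberg
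\cite{GS}, and was applied to lattices by Cairns and Ghys \cite{CG}. The preimages
of linear subspaces under the $p$-adic logarithm, which we use to join characters
to one another, are familiar from the theory of $p$-divisible groups \cite{SW}.

The proof runs as follows. Suppose that an analytic group with semisimple Lie
algebra $\g$ acts on $\Pi$ by outer automorphisms. We regard the Alexander module
of $\Pi$ as a family of vector spaces over a $p$-adic polydisc of characters. The
algebra $\g$ acts on this family and fixes each character of order dividing $p$,
and at each of these points the action can be linearized. A nilpotent element
$e\in\g$ acts linearly on the fibres over its fixed locus. An Artin--Schreier
equation shows that, within this locus, the trivial character can be joined in
every direction to a character of order $p$. Comparing the linear models at the two
ends, we find that all Jordan blocks of $e$ on the homology of $\Pi$ have the same
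size. The same must then hold for a subgroup of index $p$, and this is possible only
if the blocks have size one.

\section{Proofs}\label{s:proofs}

Subgroups of profinite groups are understood to be closed. We write $\gamma_c$ for
the terms of the lower central series of $\Pi$, and $\Pi'$, $\Pi''$ for its derived
subgroups. Let $H=\Pi/\Pi'\cong\Z_p^d$. If $\pi$ is free, put $\epsilon=0$ and
$\omega=0\in\ext^2H$. If $\pi$ is a surface group, put $\epsilon=1$ and
$\omega=\sum a_i\wedge b_i$, where $a_i,b_i$ are the standard generators. For the
correspondence between compact $p$-adic analytic groups and their Lie algebras we
refer to \cite{DDMS,Bou}. We shall use three standard facts.

\begin{enumerate}
\item[(F1)] The graded Lie algebra $L=\bigoplus L_c$, where
$L_c=\gamma_c/\gamma_{c+1}$, is the free Lie $\Z_p$-algebra on $H$ modulo the ideal
generated by $\omega$, and each $L_c$ is a free $\Z_p$-module \cite{MKS,Lab}. The
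centre of $L/pL$ is trivial, and hence so is the centre of $\Pi$.
\item[(F2)] Let $\n_c$ be the $\Q_p$-Lie algebra of $\Pi/\gamma_{c+1}$, and let
$\n=\varprojlim\n_c$. There is a filtered isomorphism
$\n\cong\prod_c(L_c\otimes\Q_p)$ inducing the identity on the associated graded
algebra. This is immediate for free groups, and for surface groups it is the
formality of closed surfaces \cite{DGMS}.
\item[(F3)] The map $\out(\pi)\to\out(\Pi)$ is injective. Indeed, $\pi$ is conjugacy
$p$-separable \cite[Theorems 1.7 and 3.2]{Par}, and an automorphism of $\pi$ that
preserves every conjugacy class is inner \cite{Gro}.
\end{enumerate}
To check the assertion about the centre in the surface case, note that the words in
the $a_i,b_i$ with no subword $b_1a_1$ form a basis of the enveloping algebra of
$L/pL$. Multiplication by $a_2$ or $b_2$ on either side preserves this set of words.
So, as in a free algebra, only scalars commute with both $a_2$ and $b_2$.

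\subsection{Detecting the Torelli group}

Let $\T$ be the kernel of $\out(\Pi)\to\GL(H)$. The group $\aut(\Pi)$ acts by
conjugation on
\[
\oo_c={\rm Der}(\n_c)/\ad(\n_c),
\]
and inner automorphisms act trivially. This gives a continuous finite-dimensional
representation of $\out(\Pi)$, which preserves a $\Z_p$-lattice by compactness.

Its restriction to $\out(\pi)$ is defined over $\Z$. Indeed, the logarithms of the
elements of the class $c$ quotient of $\pi$ span an $\aut(\pi)$-invariant
$\Z$-lattice in a $\Q$-form of $\n_c$. The derivations preserving this lattice
project to an invariant $\Z$-lattice in a $\Q$-form of $\oo_c$.

\begin{lemma}\label{l:torelli}
The group $\T$ acts unipotently on each $\oo_c$, and no non-trivial element of $\T$
acts trivially on all of them.
\end{lemma}

\begin{proof}
An automorphism that is trivial on $H$ is trivial on $L$. Such automorphisms
therefore act unipotently on $\n_c$, and hence on $\oo_c$.

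Take a non-trivial element of $\T$. Since $\Pi$ is compact and
$\bigcap\gamma_c=1$, there is a largest $c\ge1$ for which this element has a
representative $\alpha$ acting trivially on $\Pi/\gamma_{c+1}$. The formula
$x\mapsto x^{-1}\alpha(x)$ defines $\tau\in\hom(H,L_{c+1})$. By maximality of $c$,
the element $\tau$ is not in the image of $\ad:L_c\to\hom(H,L_{c+1})$. By (F1) this
map is injective modulo $p$, so its cokernel is torsion-free. Hence
$\tau\notin\ad(L_c\otimes\Q_p)$.

Grade $\n_{c+1}$ using (F2). Then $\alpha$ acts on it as $1+D$, where $D$ is the
derivation of degree $c$ that extends $\tau$. We have just seen that $D$ is not
inner. If $\delta$ is the derivation that multiplies degree $j$ by $j$, then
$\alpha\delta\alpha^{-1}=\delta-cD$. So $\alpha$ moves the class of $\delta$ in
$\oo_{c+1}$.
\end{proof}

The main step in the paper is the following proposition.

\begin{proposition}\label{p:key}
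Let $E$ be a profinite group containing $\Pi$ as a normal subgroup. Suppose that
$E/\Pi$ is $p$-adic analytic with semisimple Lie algebra $\g$. Then $\g$ acts
trivially on $H\otimes\Q_p$.
\end{proposition}

We fix such a group $E$ until the end of \S\ref{s:sl2}. Let $k=\mathbb C_p$, and put
\[
H_k=H\otimes_{\Z_p}k,\qquad \g_k=\g\otimes_{\Q_p}k,\qquad V=\hom_k(H_k,k).
\]
The element $\omega$ spans the kernel of $\ext^2H\to L_2$ and $\g$ is perfect, so
$\g$ annihilates $\omega$. Each $E/\gamma_c$ is an extension of analytic groups, and
so is analytic. By Levi's theorem we may fix a homomorphic section
$\sigma:\g\to{\rm Lie}(E/\Pi')$.

\subsection{The Alexander module over a polydisc}\label{s:alex}

Let $\Lambda=\Z_p[[H]]$, and let $A=\Pi'/\Pi''$, a $\Lambda$-module under
conjugation. The group $E/\Pi'$ acts continuously and compatibly on $\Lambda$ and
$A$. A character $\chi:H\to\mu_p\subset k^\times$ makes $k$ into a $\Lambda$-algebra
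$k_\chi$. We write $A(\chi)=k_\chi\otimes_\Lambda A$. The stabilizer of $\chi$ is
open in $E/\Pi'$, so $\g_k$ acts on $A(\chi)$ through $\sigma$.

Suppose that $\chi\neq1$. Let $K<\Pi$ be its kernel, of index $p$, and let $E_\chi$
be its stabilizer in $E$. Then $K$ is the pro-$p$ completion of $K\cap\pi$, and
$E_\chi/K$ is analytic with Lie algebra $\g$. Thus the pair $(E_\chi,K)$ again
satisfies the hypotheses of Proposition~\ref{p:key}.

\begin{lemma}\label{l:fibre}
The $\Lambda$-module $A$ is finitely generated. If $\chi\ne1$, then the localization
of $A$ at the kernel of $\Lambda\to k_\chi$ is free of rank $d-1-\epsilon$, and
$A(\chi)$ is a quotient of the $\g_k$-module $K^\ab\otimes k$.
\end{lemma}

\begin{proof}
Realize $\pi$ by a rose, or by a surface with one vertex and one face. Let
\[
C:\quad \Lambda^\epsilon\longrightarrow\Lambda^d\longrightarrow\Lambda
\]
be the cellular chain complex with coefficients in $\Lambda$. For each open subgroup
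$N\supset\Pi'$ we have $H_1(\Z_p[\Pi/N]\otimes_\Lambda C)=N^\ab$. Passing to the
inverse limit gives $H_1(C)=A$. Since $\Lambda$ is noetherian, $A$ is finitely
generated.

If $\chi\ne1$ then $H_0(\pi;k_\chi)=0$. Also $H_2(\pi;k_\chi)=0$, by Poincar\'e
duality in the surface case. After localization, therefore, the second map of $C$ is
onto and the first is split injective. This proves the freeness assertion, and shows
that $A(\chi)=H_1(k_\chi\otimes_\Lambda C)$. By Maschke's theorem the latter is
$k_\chi\otimes_\Lambda K^\ab$. The resulting isomorphism
$A(\chi)\to k_\chi\otimes_\Lambda K^\ab$ is induced by the inclusion $\Pi'\subset K$,
so it is $E_\chi$-equivariant, and hence $\g_k$-equivariant.
\end{proof}

Choose a basis $h_1,\dots,h_d$ of $H$ and an element $\varpi\in k$ with
$\varpi^{p-1}=-p$. Let $R=k\langle y_1,\dots,y_d\rangle$ be the Tate algebra of
power series whose coefficients tend to zero, with the Gauss norm. We use the basic
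properties of such algebras from \cite{BGR}. Map $\Lambda$ to $R$ by
$h_i\mapsto1+\varpi y_i$, and put
\[
M=R\otimes_\Lambda A .
\]
The map $h\mapsto\log h\in R$ extends to a $k$-linear map $\ell:H_k\to R$. Put
\[
w_i=\varpi^{-1}\ell(h_i)=\sum_{j\ge1}(-1)^{j-1}\frac{\varpi^{j-1}}{j}\,y_i^j .
\]
The $j$th coefficient has valuation $(j-1)/(p-1)-v_p(j)$. This is zero for $j=1,p$
and positive otherwise. Thus $\|w_i\|=1$, and over the residue field of $k$ we have
\begin{equation}\label{e:AS}
\overline{w}_i=y_i-y_i^p .
\end{equation}

By the Weierstrass preparation theorem, $R$ is free of rank $p^d$ over the Tate
algebra $k\langle w_1,\dots,w_d\rangle$. It is \'etale over this algebra because
$dw_i/dy_i=(1+\varpi y_i)^{-1}$ is a unit. Since $|\zeta-1|\le|\varpi|$ for
$\zeta\in\mu_p$, each of the $p^d$ characters $\chi:H\to\mu_p$ defines a maximal
ideal $\m_\chi$ of $R$. These ideals lie over $w=0$, and by counting they are all the
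points over $w=0$. For each of them, \'etaleness shows that $\ell$ identifies the
$\m_\chi$-adic completion of $R$ with the power series ring
\[
\wS=\prod_{j\ge0}{\rm Sym}^jH_k .
\]
Let $\wM_\chi$ be the $\m_\chi$-adic completion of $M$, viewed as an $\wS$-module.

\begin{lemma}\label{l:derive}
The algebra $\g_k$ acts on $R$ by continuous $k$-linear derivations, and acts
$k$-linearly on $M$. For $X\in\g_k$, $f\in R$, $u\in M$ and $h\in H_k$ we have
\[
X(fu)=X(f)u+fX(u),\qquad X(\ell(h))=\ell(Xh),\qquad X(R)\subset\ell(XH_k)R .
\]
\end{lemma}

\begin{proof}
An element $g\in E/\Pi'$ acts isometrically on $R$ by
$y_i\mapsto(g(h_i)-1)/\varpi$, and acts diagonally on $M$. Choose generators
$u_1,\dots,u_s$ of $A$, and give $M$ the quotient norm from $R^s$. Submodules of
$R^s$ are closed, so $M$ is a Banach space.

Let $\mathfrak a$ be the maximal ideal of $\Lambda$. Elements of $\mathfrak a^N$ have
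norm at most $|\varpi|^N$ in $R$. For $g$ close enough to the identity we have
$g(h_i)-h_i\in\mathfrak a^{N+1}$ and $g(u_j)-u_j\in\mathfrak a^NA$ for all $i,j$. The
first condition gives $\|g(y_i)-y_i\|\le|\varpi|^N$, so $g-1$ has operator norm at
most $|\varpi|^N$ on $R$. The same bound on $M$ follows from
\[
(g-1)(f\otimes u_j)=(g(f)-f)\otimes g(u_j)+f\otimes(g(u_j)-u_j).
\]
Both actions are thus continuous for the operator norm. A continuous homomorphism
from a $p$-adic Lie group to the unit group of a $\Q_p$-Banach algebra is analytic
\cite[III, \S8.1]{Bou}. We differentiate the two actions, compose with $\sigma$, and
extend scalars to $k$.

The first two identities are the derivatives of $g(fu)=g(f)g(u)$ and
$g(\ell(h))=\ell(gh)$. The second gives
$X(y_i)=\varpi^{-1}(1+\varpi y_i)\ell(Xh_i)$. The inclusion now follows from
$X(f)=\sum_i(\partial f/\partial y_i)X(y_i)$.
\end{proof}

In particular $X(R)\subset\m_\chi$ for every $\chi:H\to\mu_p$. So $\g_k$ preserves
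the powers of $\m_\chi$ and acts on $\wM_\chi$. The induced action on $\wS$ is the
natural linear one, and the induced action on $M/\m_\chi M=A(\chi)$ is the one
defined earlier.

\subsection{Linear models at torsion characters}

Define $\partial:\ext^3H_k\to\wS\otimes\ext^2H_k$ by
\[
\partial(a\wedge b\wedge c)=a\otimes b\wedge c-b\otimes a\wedge c+c\otimes a\wedge b.
\]

\begin{lemma}\label{l:models}
There are $\g_k$-equivariant isomorphisms of $\wS$-modules
\begin{align*}
\wM_\chi&\cong\wS\otimes_kA(\chi)\qquad\text{for }\chi\ne1,\\
\wM_1&\cong\big(\wS\otimes_k\ext^2H_k\big)\big/
\big(\wS\,\partial(\ext^3H_k)+\wS\,\omega\big),
\end{align*}
where $\g_k$ acts diagonally on the right-hand sides.
\end{lemma}

\begin{proof}
Suppose that $\chi\ne1$. The $\g_k$-modules $M/\m_\chi^jM$ are finite-dimensional,
and hence completely reducible. Lifting one step at a time, we obtain an equivariant
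section $A(\chi)\to\wM_\chi$. The module $\wM_\chi$ is free by Lemma~\ref{l:fibre},
so the induced map $\wS\otimes A(\chi)\to\wM_\chi$ is an isomorphism.

Now consider the trivial character. By Levi's theorem, $\sigma$ lifts successively to
compatible sections $\g\to{\rm Lie}(E/\gamma_c)$. Through these, $\g$ acts on $\n$ by
derivations. Identify $\n$ with $\prod(L_c\otimes\Q_p)$ by (F2), and write the action
as $\theta=\theta_0+\theta_1+\cdots$, where $\theta_j(X)$ is a derivation of degree
$j$. Here $\theta_0$ is the action induced by the action on $H$.

Let $j\geq1$ be least with $\theta_j\ne0$. Then $\theta_j$ is a $1$-cocycle of $\g$
with values in the finite-dimensional module of derivations of degree $j$. By
Whitehead's lemma, $\theta_j(X)=[\theta_0(X),D]$ for one such derivation $D$.
Conjugating by $\exp D$ removes $\theta_j$ and leaves the lower terms unchanged. The
product of these successive conjugations converges. We may therefore assume that
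$\theta=\theta_0$.

Let $I$ be the augmentation ideal of $\Lambda$. Then
\[
M/\m_1^jM=k\otimes_{\Z_p}(A/I^jA)=k\otimes_{\Z_p}(\Pi'/\Pi''\gamma_{j+2}).
\]
The logarithm identifies the last space, $\g_k$-equivariantly, with
$k\otimes_{\Q_p}(\n_{j+1}'/\n_{j+1}'')$. On this space $h\in H$ acts as
$\exp(\ad h)$, so $\ell(h)$ acts as $\ad h$. Hence $\wM_1$ is the completion by degree
of the ${\rm Sym}(H_k)$-module $k\otimes(L'/L'')$, with its natural $\g_k$-action.

For a free Lie algebra this module is generated by $\ext^2H_k$, subject only to the
Jacobi relations $\partial(\ext^3H_k)$; see \cite[\S6]{PS}. Dividing the Lie algebra
by the ideal generated by $\omega$ divides the module by the submodule generated by
$\omega$.
\end{proof}

\subsection{Joining the trivial character to a character of order $p$}

By the \emph{type} of an endomorphism of a finite-dimensional vector space we mean
the sequence of ranks of its powers, starting with the zeroth. The type is unchanged
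by extension of scalars, and for a nilpotent endomorphism it determines the sizes of
the Jordan blocks.

For non-zero $x\in V$, let $\iota_x$ denote contraction with $x$ on
$\ext^*H_k$, and put
\[
Q_x=(\ker x)/k\,\iota_x\omega .
\]
This space has dimension $d-1-\epsilon$. If $e\in\g_k$ annihilates $x$, then $e$
commutes with $\iota_x$ and acts on $Q_x$.

\begin{proposition}\label{p:compare}
Let $e\in\g_k$, and suppose that $W=\{x\in V:ex=0\}$ is non-zero. Then there is a
character $\chi$ of order $p$ such that, for every non-zero $x\in W$, the type of $e$
on $Q_x$ equals its type on $A(\chi)$.
\end{proposition}

\begin{proof}
Let $U$ be a non-zero subspace of $W$, let $U^\perp\subset H_k$ be its annihilator,
and put $R_U=R/\ell(U^\perp)R$. Since $eH_k\subset U^\perp$, Lemma~\ref{l:derive}
shows that $e$ induces an $R_U$-\emph{linear} endomorphism of $R_U\otimes_RM$.

The ring $R_U$ is finite and \'etale over a Tate algebra in $\dim U$ variables. It is
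therefore regular, and so is a finite product of domains. Every character
$H\to\mu_p$ is a point of its spectrum. Let $B_U$ be the factor whose spectrum
contains the trivial character, and let $t(U)$ be the type of $e$ on
${\rm Frac}(B_U)\otimes_RM$.

Suppose that $\chi:H\to\mu_p$ is a point of ${\rm Spec}\,B_U$. By Krull's
intersection theorem, the domain $B_U$ embeds in its completion at $\chi$, which is
the power series ring $\wS/U^\perp\wS$. Let $\Omega_U$ be the field of fractions of
this ring. Then $t(U)$ is the type of $e$ on $\Omega_U\otimes_{\wS}\wM_\chi$. We
compute this in two cases, using Lemma~\ref{l:models}.

If $\chi\ne1$, the space is $\Omega_U\otimes_kA(\chi)$, and $e$ acts on the second
factor only. Thus
\begin{equation}\label{e:chi}
t(U)=\text{the type of $e$ on $A(\chi)$}
\qquad\text{if }1\neq\chi\in{\rm Spec}\,B_U .
\end{equation}

If $\chi=1$ and $U=kx$, then $\Omega_U=k((z))$, with $h\in H_k$ mapping to $x(h)z$.
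The map $\partial$ becomes $z\iota_x$, so the space is
\[
k((z))\otimes_k\Big(\ext^2H_k\big/\big(\iota_x\ext^3H_k+k\omega\big)\Big).
\]
The complex $(\ext^*H_k,\iota_x)$ is exact because $x\neq0$. Hence $\iota_x$
identifies the second factor with $Q_x$, compatibly with $e$. Thus
\begin{equation}\label{e:one}
t(kx)=\text{the type of $e$ on $Q_x$}.
\end{equation}

We claim that ${\rm Spec}\,B_{kx}$ contains a non-trivial character $\chi_x$. Scale
$x$ so that $\max_i|x(h_i)|=1$. Then $B_{kx}$ is finite and \'etale over
$k\langle z\rangle$, where $w_i=x(h_i)z$. If its rank is $r$, it has $r$ distinct
points over $z=0$, and each is a character $H\to\mu_p$. So it suffices to exclude
$r=1$. In that case $B_{kx}=k\langle z\rangle$, and $y_i$ maps to a series of norm at
most one. By \eqref{e:AS}, the reduction of this series is a polynomial $f_i(z)$ over
the residue field with
\[
f_i-f_i^p=\overline{x(h_i)}\,z .
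\]
The left-hand side is constant or has degree at least $p$. This is impossible when
$|x(h_i)|=1$, which proves the claim.

Finally, ${\rm Spec}\,B_{kx}$ is a connected subset of ${\rm Spec}\,R_W$ containing
the trivial character, so it lies in ${\rm Spec}\,B_W$. Applying \eqref{e:chi} to
$\chi_x$, first with $U=kx$ and then with $U=W$, gives $t(kx)=t(W)$. By
\eqref{e:one}, the type of $e$ on every $Q_x$ is $t(W)$. Any one of the characters
$\chi_x$ therefore has the required property.
\end{proof}

\subsection{Jordan blocks}\label{s:sl2}

Let $\mathfrak s\cong\mathfrak{sl}_2(k)$ be a subalgebra of $\g_k$, let
$e\in\mathfrak s$ be a non-zero nilpotent element, and let $W$ be the kernel of $e$
on $V$. Write $J_m$ for the irreducible $\mathfrak s$-module of dimension $m$. On it,
$e$ acts as a single Jordan block.

Let $m$ be largest such that $J_m$ occurs in $H_k$, and let $a$ be its multiplicity.
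Then $e^{m-1}$ has rank $a$ on $H_k$, and $e^{m-1}V$ is a non-zero subspace of $W$.
Moreover,
\begin{equation}\label{e:drop}
\text{if }0\ne x\in e^{m-1}V,\text{ then $e^{m-1}$ has rank less than $a$ on }\ker x.
\end{equation}
To see this, write $x=e^{m-1}v$. Then $v(e^{m-1}h)=\pm x(h)$ for all $h\in H_k$. So
$v$ vanishes on $e^{m-1}(\ker x)$ but not on $e^{m-1}H_k$.

\begin{lemma}\label{l:isotypic}
As an $\mathfrak s$-module, $H_k\cong J_m^{\oplus a}$.
\end{lemma}

\begin{proof}
Write $H_k=P\oplus P'$, where $P\cong J_m^{\oplus a}$ and $P'$ is the sum of the
other isotypic components. Suppose that $P'\ne0$. Then there is a non-zero $x'\in W$
that vanishes on $P$. The map $V\to H_k$, $v\mapsto\iota_v\omega$, is equivariant, so
$\iota_{x'}\omega\in P'$. Hence $P$ embeds in $Q_{x'}$, and $e^{m-1}$ has rank at
least $a$ on $Q_{x'}$. On the other hand, by \eqref{e:drop} it has rank less than $a$
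on $Q_x$ when $0\ne x\in e^{m-1}V$. This contradicts Proposition~\ref{p:compare}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
Suppose that $\g$ acts non-trivially. Then some simple factor of $\g_k$ acts
faithfully on $H_k$, so we can choose $\mathfrak s$ with $m\ge2$. Let $\chi$ be given
by Proposition~\ref{p:compare}, and let $K$ be its kernel.

Lemma~\ref{l:isotypic} applies also to the pair $(E_\chi,K)$, with the same
$\mathfrak s$, and shows that $K^\ab\otimes k$ is isotypic. This module maps onto
$H_k$, so it is a sum of copies of $J_m$. By Lemma~\ref{l:fibre}, so is $A(\chi)$.
Thus $m$ divides both $d$ and $d-1-\epsilon$. If $\pi$ is free, this is a
contradiction.

If $\pi$ is a surface group, we conclude that $m=2$ and $a=d/2\ge2$. Then
$A(\chi)\cong J_2^{\oplus(a-1)}$, so $e$ has rank $a-1$ on $Q_x$ for every non-zero
$x\in W$. Regard $\omega$ as a symplectic form on $V$. A complement to $W$ in $V$ has
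dimension $a\ge2$, and $k$ is algebraically closed. The complement therefore contains
a non-zero vector $v$ with $\omega(v,ev)=0$. Put $x=ev\neq0$. Then
\[
\iota_v\omega\in\ker x\qquad\text{and}\qquad e(\iota_v\omega)=\iota_x\omega\ne0 .
\]
So $e(\ker x)$ contains the line that is factored out in forming $Q_x$. By
\eqref{e:drop}, $e(\ker x)$ has dimension at most $a-1$. Hence $e$ has rank at most
$a-2$ on $Q_x$, a contradiction.
\end{proof}

\subsection{Deduction of the main results}

\begin{proof}[Proof of Theorem~\ref{t:padic}]
Let $G<\out(\Pi)$ be analytic and not virtually solvable. Its Lie algebra is not
solvable, so it has a non-zero semisimple subalgebra $\g$. This is the Lie algebra of
an infinite closed subgroup $G_1<G$. Since $\Pi$ has trivial centre, the preimage $E$
of $G_1$ in $\aut(\Pi)$ is an extension of $G_1$ by $\Pi$. By
Proposition~\ref{p:key}, an open subgroup $G_2$ of $G_1$ lies in $\T$.

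By Lemma~\ref{l:torelli}, the image of $G_2$ in $\GL(\oo_c)$ is unipotent. Its Lie
algebra is a nilpotent quotient of $\g$, so is zero. The image is thus a finite
unipotent group in characteristic zero, and is trivial. This holds for all $c$, so
Lemma~\ref{l:torelli} gives $G_2=1$, a contradiction.
\end{proof}

\begin{lemma}\label{l:index}
Let $\OO$ be $\Z$ or $\Z_p$, let $\G$ be $\OO$-reductive, and let $\G_0<\G$ have
finite index. Then $\G_0$ is $\OO$-reductive and $\hom(\G_0,\OO)=0$.
\end{lemma}

\begin{proof}
Let $U$ be a representation of $\G_0$ over the fraction field of $\OO$ that preserves
an $\OO$-lattice. The induced representation of $\G$ also preserves a lattice, so it
is completely reducible. By Clifford's theorem it remains so on restriction to the
normal core $\G_1$ of $\G_0$. Hence $U$ is completely reducible under $\G_1$, and
averaging projections over $\G_0/\G_1$ shows that it is completely reducible under
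$\G_0$. A non-zero homomorphism $f:\G_0\to\OO$ would give the representation
$\left(\begin{smallmatrix}1&f\\0&1\end{smallmatrix}\right)$, which is not completely
reducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\phi$ be the given homomorphism. By (F3) we may regard it in both cases as
taking values in $\out(\Pi)$. Let $G$ be the closure of $\phi(\G)$.

In both cases $\G$ acts completely reducibly on each $\oo_c$. In case (1) this is
because the action is defined over $\Z$, and complete reducibility survives the
extension from $\Q$ to $\Q_p$. The group $G$ has the same invariant subspaces as
$\G$, so it too acts completely reducibly. By Clifford's theorem, so does its normal
subgroup $G\cap\T$. But $G\cap\T$ acts unipotently, so it acts trivially on every
$\oo_c$. Lemma~\ref{l:torelli} now gives $G\cap\T=1$.

Thus $G$ is isomorphic to a closed subgroup of $\GL(H)$, and is analytic. By
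Theorem~\ref{t:padic} it is virtually solvable.

In case (1), $\phi(\G)$ is then a virtually solvable subgroup of $\GL(d,\Z)$, so it
is virtually polycyclic by Mal'cev's theorem. If it were infinite, a finite-index
subgroup of $\G$ would map onto $\Z$, contrary to Lemma~\ref{l:index}.

In case (2), suppose that $G$ is infinite. Its Lie algebra is non-zero and solvable,
so some open subgroup $G_0$ maps continuously onto $\Z_p$. The finite-index subgroup
$\phi^{-1}(G_0)$ has dense image in $G_0$, and therefore has a non-zero homomorphism
to $\Z_p$. This again contradicts Lemma~\ref{l:index}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:lattice}]
Starkov \cite{Sta} proved that, under exactly the stated hypothesis, $H^1(\G;U)=0$ for
every finite-dimensional real representation $U$ of $\G$. The same then holds for
complex representations. Applying this to modules of the form $\hom(U_1,U_2)$ shows
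that every finite-dimensional complex representation of $\G$ is completely reducible.

The fields $\Q$ and $\Q_p$ embed abstractly in $\mathbb C$. Complete reducibility
descends to subfields, because an equivariant projection onto a submodule is a
solution of a system of linear equations. So $\G$ is $\Z$-reductive and
$\Z_p$-reductive, and Theorem~\ref{t:main} applies.
\end{proof}

\section{Weaker Hypotheses}\label{s:alt}

A representation in characteristic zero is completely reducible exactly when the
Zariski closure of its image has trivial unipotent radical. The argument still gives
information when these radicals are merely bounded in dimension.

\begin{theorem}\label{t:bounded}
Let $\G$ be a group. Suppose that there is a number $N$ such that, for every $r$ and
every $\rho:\G\to\GL(r,\Z)$, the unipotent radical of the Zariski closure of
$\rho(\G)$ has dimension at most $N$. Then every homomorphism $\G\to\out(\pi)$ has
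virtually abelian image.
\end{theorem}

\begin{proof}
Let $G$ be the closure of the image of $\G$ in $\out(\Pi)$. Let $\rho_c$ be the
representation of $G$ on $(H\otimes\Q_p)\oplus\oo_1\oplus\dots\oplus\oo_c$, and let
$Z_c$ be the Zariski closure of its image. This is also the Zariski closure of the
image of $\G$, on which $\rho_c$ is defined over $\Z$.

The group $Z_c$ lies in the image of the algebraic group $\aut(\n_c)$, whose kernel on
$H\otimes\Q_p$ is unipotent. So the kernel $U_c$ of the action of $Z_c$ on
$H\otimes\Q_p$ is a normal unipotent subgroup, and $\dim U_c\le N$. The projections
$Z_{c+1}\to Z_c$ are surjective, and hence so are the maps $U_{c+1}\to U_c$. For large
$c$ the dimensions of the $U_c$ are constant, and then these maps are isomorphisms,
because unipotent groups in characteristic zero have no non-trivial finite subgroups.

Thus the kernels of the $\rho_c$ are eventually constant. By Lemma~\ref{l:torelli}
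their intersection is trivial, so some $\rho_c$ is faithful. Therefore $G$ is
analytic, and Theorem~\ref{t:padic} shows that it is virtually solvable. Solvable
subgroups of $\out(\pi)$ are virtually abelian, by \cite{Ali,BFH} for free groups and
by \cite{BLM} for surface groups.
\end{proof}

Our criterion can also be combined with that of Bridson and Wade, whose theorem is
used in the next proof.

\begin{theorem}\label{t:series}
Suppose that $\G$ has a finite subnormal series in which each quotient is either
$\Z$-reductive or $\Z$-averse. Then every homomorphism $\G\to\out(F_n)$ has finite
image.
\end{theorem}

\begin{proof}
Consider the class of groups whose finite-index subgroups have only finite images in
$\out(F_n)$. It contains the $\Z$-reductive groups by Theorem~\ref{t:main} and
Lemma~\ref{l:index}, and the $\Z$-averse groups by \cite{BW}. It suffices to show that
it is closed under extensions.

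Suppose that $\Delta\lhd\G$ and $\G/\Delta$ belong to the class. Let
$\phi:\G_0\to\out(F_n)$ be a homomorphism, where $\G_0<\G$ has finite index. As
$\out(F_n)$ is virtually torsion-free, we may shrink $\G_0$ so that $\phi(\G_0)$ is
torsion-free. The finite group $\phi(\G_0\cap\Delta)$ is then trivial. So $\phi$
factors through a finite-index subgroup of $\G/\Delta$, and has finite image.
\end{proof}

We close with three limitations on possible strengthenings.

\begin{remark}
In Theorem~\ref{t:padic}, ``solvable'' cannot be replaced by ``nilpotent''. If $\Pi$
is free on $x,y$, the automorphisms $x\mapsto x^s$, $y\mapsto yx^t$, with
$s\in\Z_p^\times$ and $t\in\Z_p$, form a copy of $\Z_p\rtimes\Z_p^\times$ that acts
faithfully on $H$.
\end{remark}

\begin{remark}
Proposition~\ref{p:key} cannot be detected in any one nilpotent quotient. If $\Pi$ is
free and $c\ge2$, then $\aut(\Pi/\gamma_c)\to\GL(d,\Z_p)$ is a surjection of analytic
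groups. By Levi's theorem it splits over an open subgroup of ${\rm SL}(d,\Z_p)$. This
is why the characters of order $p$ are needed as well as the trivial one.
\end{remark}

\begin{remark}
In contrast with the higher-rank results of \cite{Hae,GHL},
Corollary~\ref{c:lattice} does not extend to outer automorphism groups of all
torsion-free hyperbolic groups. Let $\G$ be a torsion-free uniform lattice in
${\rm Sp}(m,1)$. The automorphisms of the hyperbolic group $\G\ast\langle t\rangle$
that fix $\G$ pointwise and send $t$ to $t\gamma$, for $\gamma\in\G$, give an
embedding of $\G$ in $\out(\G\ast\langle t\rangle)$.
\end{remark}

\end{document}
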